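# A polynomial bound for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the torsion subgroup of an elliptic curve over a number field of degree $d$ has order $O_\varepsilon(d^{2+\varepsilon})$, uniformly in the curve and the field. This proves the conjecture that the bound in Merel's theorem can be taken polynomial in $d$.

## 1. Introduction

**Theorem 1.** *For every $\varepsilon>0$ there is an effectively computable $C_\varepsilon$ such that, for every number field $K$ and every elliptic curve $E/K$,*
$$\#E(K)_{\rm tors}\le C_\varepsilon\,[K:\mathbb Q]^{2+\varepsilon}.$$

In particular, every non-cuspidal point of $X_1(N)$ has degree $\gg_\varepsilon N^{1/2-\varepsilon}$.

### Previous results

Put $d=[K:\mathbb Q]$. After work of Mazur and Kamienny, Merel [Me] bounded $\#E(K)_{\rm tors}$ in terms of $d$ alone. Yap [Ya] has recently announced another proof of that theorem.

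To my knowledge, the best previous general bounds are exponential. Oesterlé proved $p\le(1+3^{d/2})^2$ for a point of prime order $p$ (see [DKSS]), and Parent [Pa1] proved an exponential bound for prime powers. The existence of a polynomial bound is a well-known conjecture [CP2, Conjecture 1.2].

Polynomial bounds were known under additional hypotheses:

- for integral $j$-invariant, where Hindry and Silverman [HS] obtained $O(d\log 2d)$;
- for bounded Szpiro ratio, by Petsche [Pe];
- for curves geometrically isogenous to a curve over $\mathbb Q$, by Bourdon and Genao [BG].

Derickx and Stoll [DS] obtained $p\le 3d+1$ for large $d$, assuming conjectures on the sparsity of newforms of high analytic rank.

Theorem 1 is unconditional and covers all curves. I do not claim that the exponent $2$ is optimal. Curves with complex multiplication attain the order $d\log\log d$ (see [CP1]), which is the expected truth.

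### The method

The height–discrepancy inequality of Baker and Petsche [BP] gives $\#E(K)_{\rm tors}\ll d\,(h(j_E)+\log 2d)$. The problem is to remove $h(j_E)$. To do so we carry out a similar analysis of Green functions on the modular curve, in place of $E$.

We show that distinct points of large height on the modular curve are almost orthogonal for the Néron–Tate pairing, with errors only logarithmic in the level (Theorem 2). On the other hand, Kato's theorem implies that a *positive* combination $\sum n^{-1}e^{-n/U}T_n$ of Hecke correspondences almost annihilates the rational points of the Jacobian. Its degree is much smaller than the genus. These two facts are incompatible for a point of small degree.

Several ideas come from elsewhere. Theorem 2(a) is a uniform form of Mumford's gap principle [Mu], and its archimedean part uses Elkies' heat kernel argument, as in [BP]. Theorem 2(c) is an arithmetic counterpart of the repulsion estimates of Hwang–To [HT] and Bakker–Tsimerman [BT]; it is proved with an interpolation determinant. Bounding heights through rank zero quotients goes back to Dem'janenko and Manin, and was developed for $X_0(p)$ by Parent [Pa2]. Playing upper and lower height bounds against each other follows Bilu and Parent [BiP].

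## 2. Notation and standard facts

Until §7, the letter $C$ and all implied constants are absolute and effective. The value of $C$ may change from line to line.

### 2.1. Modular curves

Let $M\mid N$ and $4\mid N$, with $N$ larger than a suitable absolute constant. Let $\mathcal Y/\mathbb Q$ be the fine moduli space of triples $y=(E_y,P_y,Q_y)$, where $P_y,Q_y$ have orders $N,M$ and $\langle P_y\rangle\cap\langle Q_y\rangle=0$. Let $\mathcal X$ be its compactification. The reader may take $M=1$ on a first reading.

The curve $\mathcal X$ has $\phi(M)$ geometric components, permuted transitively by Galois. Let $X$ be one of them and $Y$ its non-cuspidal part. The map $j:X\to\mathbb P^1$ has degree
$$V\asymp MN^2.$$

For $y\in X(\overline{\mathbb Q})$, let $h(y)$ be the absolute logarithmic Weil height of $j(y)$, with $h=0$ at the cusps. Put
$$\bar y=[\,y-V^{-1}j^*(\infty)\,]\in \operatorname{Jac}(X)(\overline{\mathbb Q})\otimes\mathbb R .$$
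This space carries the Néron–Tate inner product. By the Manin–Drinfeld theorem, $\bar c=0$ for every cusp $c$.

**Theorem 2.** *For distinct $y,z\in Y(\overline{\mathbb Q})$:*

(a) $\ \langle\bar y,\bar z\rangle\le \big(h(y)+h(z)+C\log N\big)/V$;

(b) $\ \|\bar y\|^2\ge h(y)/7-C\log N$;

(c) $\ \langle\bar y,\bar z\rangle\ge -C\big((h(y)+h(z))/\sqrt N+\log N\big)$.

We write $\sum_v$ for the sum over the places of a sufficiently large number field, with the weights used for absolute heights. Put $L_v(y)=\log^+|j(y)|_v$. Put $\ell_v=\log N$ if $v\mid\infty$, and $\ell_v=-\log|N|_v$ otherwise. Thus $\sum_v\ell_v=2\log N$ and $\big|\log|2|_v\big|\le\ell_v$.

The rest of §2 also applies to the connected curve $X(N)$ of full level $N$, which covers $X$. A *marked point* is a nonzero element of $\langle P,Q\rangle$, or of $E[N]$ in the case of $X(N)$.

### 2.2. Coordinates and Néron functions

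Normalize the $x$-coordinate by $x(\frac N2P)=0$ and $x(\frac N4P)=1$. Over an algebraically closed field, $E$ then has the equation
$$\xi^2=x^3+Ax^2+x,\qquad \Delta=16(A^2-4),\qquad (\Delta+16)^3=j\Delta .$$
The function $A$ is a Hauptmodul for $\Gamma_1(4)$, and $A:Y\to\mathbb A^1\setminus\{\pm2\}$ is étale. Differentiation gives
$$(dj/dA)^6=16\,j^4(j-1728)^3/(A^2-4)^5. \tag{1}$$

Let $\lambda_v$ be the Néron function, normalized as in [BP] and [Si2, Ch. VI]. For nonzero $R\ne\pm S$ it satisfies
$$\log|x(R)-x(S)|_v=2\lambda_v(R)+2\lambda_v(S)-\lambda_v(R+S)-\lambda_v(R-S)+\tfrac16\log|\Delta|_v. \tag{2}$$
For nonzero $R\in E[N]$ we have
$$|\lambda_v(R)|,\quad \big|\log|\Delta|_v\big|,\quad \log^+|A|_v,\quad \log^+|x(R)|_v\ \le\ C(L_v+\ell_v). \tag{3}$$
The first bound follows from the explicit formulas for $\lambda_v$. The next two follow from the equations for $\Delta$, and the last from (2) with $S=\frac N2P$.

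By [BP, Propositions 4 and 7], any $k\le N$ distinct points satisfy
$$\sum_{a\ne b}\lambda_v(R_a-R_b)\ge -Ck(L_v+\ell_v). \tag{4}$$

For each marked point $R$ there is a Siegel unit $u_R\in\mathcal O(Y)^\times\otimes\mathbb Q$ with
$$\lambda_v(R_w)=-\log|u_R(w)|_v\qquad\text{for all $v$ and all } w\in Y(\mathbb C_v).$$
Explicitly, $u_R=\Delta^{1/12}\psi_n(R)^{-1/(n^2-1)}$, where $n=N+1$ and $\psi_n$ is the division polynomial.

### 2.3. Green functions

Let $X_v$ be the complex or Berkovich analytification of $X$ over $\mathbb C_v$. For potential theory at finite places see [Th, Zh].

On the $j$-line take the uniform probability measure on $|j|=1$ if $v\mid\infty$, and the point mass at the Gauss point otherwise. Let $\nu_v$ be its pullback to $X_v$, divided by $V$. Let $G_v$ be the symmetric Green function defined by
$$dd^cG_v(\cdot,z)=\nu_v-\delta_z,\qquad \int G_v(\cdot,z)\,d\nu_v=0.$$
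It has the singularity $-\log|\cdot|_v$ on the diagonal. We extend $G_v$ and $h$ linearly to divisors.

On the $j$-line the Green function is $G^0_v(a,b)=\log^+|a|_v+\log^+|b|_v-\log|a-b|_v$, with $G^0_v(a,\infty)=\log^+|a|_v$. Comparing Laplacians and means gives, for a nonzero rational function $F$,
$$\log|F(y)|_v=\int\log|F|_v\,d\nu_v-G_v(y,\operatorname{div}F), \tag{5}$$
and also
$$G_v(y,j^*(b))=G_v^0(j(y),b). \tag{6}$$
The analogue of (6) holds for the covering $X(N)\to X$.

By the Faltings–Hriljac formula (see [Zh]), the Néron–Tate pairing of disjoint divisors $D,D'$ of degree zero is $-\sum_vG_v(D,D')$. This fixes our normalization. Apply it to $y-V^{-1}j^*(a)$ and $z-V^{-1}j^*(b)$ for general $a,b$. By (6) and the product formula,
$$\langle\bar y,\bar z\rangle=\frac{h(y)+h(z)}V-\sum_vG_v(y,z)\qquad(y\ne z\in X(\overline{\mathbb Q})). \tag{7}$$

If a rational function $t$ has a simple zero at $y$, then
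$$\|\bar y\|^2=\frac{2h(y)}V-\sum_v\gamma_v,\qquad \gamma_v=\lim_{z\to y}\big(G_v(y,z)+\log|t(z)|_v\big). \tag{8}$$
Indeed, (5) and (7) at a general point show that $\sum_v\int\log|t|_v\,d\nu_v=h(\operatorname{div}t)/V$. Now apply (7) to $y$ and $y-\operatorname{div}t$, and use (5).

### 2.4. Cusp discs

Put $\rho_v=e^{-4\pi}$ if $v\mid\infty$, and $\rho_v=1$ otherwise. The Tate parameter $q$ identifies $D_0=\{|q|_v<\rho_v\}$ with a neighbourhood of $\infty$ in the $j$-line. On it $|j|_v>1$, and for finite $v$ it is exactly $\{|j|_v>1\}$.

The preimage of $D_0$ in $X_v$ is a disjoint union of discs $D_c$, one for each cusp $c$. The disc $D_c$ has a coordinate $s$ with $s^{n_c}=q$, where $n_c\mid N$ is the width of $c$.

## 3. A lower bound for the Green functions

**Proposition 3.** *We have $G_v\ge-\eta_v$ on $X_v\times X_v$, where $\eta_v=C\ell_v/V$.*

By (7), this proves Theorem 2(a).

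*Proof.* The function $G_v(\cdot,z)$ is superharmonic off $S=\operatorname{supp}\nu_v$. By the minimum principle in each variable, it suffices to prove the bound on $S\times S$.

**Archimedean places.** Let $K_t$ be the hyperbolic heat kernel of $Y(\mathbb C)$, a surface of area $\pi V/3$. Put
$$H(y,z)=2\pi\int_0^\infty\Big(K_t(y,z)-\frac3{\pi V}\Big)dt .$$
By Selberg's theorem [Se], the spectrum on the orthogonal complement of the constants lies in $[3/16,\infty)$. So for $t\ge2$,
$$\Big|K_t(y,z)-\frac3{\pi V}\Big|\le e^{-3(t-2)/16}\sqrt{K_2(y,y)K_2(z,z)} .$$
The kernel $K_2$ is at most the heat kernel of $\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H$, so it is $O(1)$ on $S\times S$. Use this estimate for $t\ge6\log V$, and use $K_t\ge0$ for smaller $t$. We get $H\ge-C(\log V)/V$ on $S\times S$.

Summing $K_t$ over a fibre of $j$ gives the heat kernel of level one. Hence $\int H(y,w)\,d\nu_v(w)=p(j(y))/V$ for a fixed continuous function $p$. The function
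$$y\mapsto H(y,z)-p(j(y))/V-G_v(y,z)$$
is harmonic on $Y(\mathbb C)$ and square-integrable for the hyperbolic measure. Its Fourier expansions show that it extends harmonically over the cusps, so it is constant. Integration against $\nu_v$ shows that this constant is $O(1/V)$ for $z\in S$. Thus $G_v=H+O(1/V)$ on $S\times S$.

**Finite places.** By the analogue of (6) for $X(N)\to X$, we may assume $X=X(N)$, so that $V\asymp N^3$. We invert the Bernoulli distribution, in the spirit of [KL].

The cusps correspond to the surjective linear forms $\chi:(\mathbb Z/N)^2\to\mathbb Z/N$, up to sign. For $a\neq0$ in $(\mathbb Z/N)^2$, the order of $u_a$ at $\chi$ is $\frac N2B_2(\chi(a)/N)$, where
$$B_2(t)=\frac1{2\pi^2}\sum_{n\ne0}\frac{e^{2\pi int}}{n^2}.$$
Fix a cusp $c$, corresponding to $\chi_0$. Let $\mu$ be the Möbius function and $\bar r$ the inverse of $r$ modulo $N$. Put
$$\beta_a=\frac{4\pi^2}{N^3}\sum_{\substack{r\ge1\\(r,N)=1}}\frac{\mu(r)}{r^2}\cos\frac{2\pi\bar r\chi_0(a)}N=O(N^{-3}).$$
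Orthogonality of characters and Möbius inversion give
$$\sum_{a}\beta_a\frac N2B_2\Big(\frac{\chi(a)}N\Big)=\sum_{\substack{k\in\mathbb Z\\k\chi=\chi_0}}\frac1{k^2}\sum_{r\mid k}\mu(r)=\begin{cases}1&\text{if }\chi=\pm\chi_0,\\0&\text{otherwise.}\end{cases}$$
The term $a=0$ does not depend on $\chi$. Comparing degrees, we obtain
$$\sum_{a\ne0}\beta_a\operatorname{div}u_a=c-V^{-1}j^*(\infty).$$
By (5) and (6),
$$G_v(w,c)=L_v(w)/V+\sum_{a\ne0}\beta_a\lambda_v(a_w)+\text{const}.$$

If $|j(w)|_v\le1$, then $E_w$ has good reduction. The numbers $\lambda_v(a_w)$ are then nonnegative, and by the distribution relation their sum is $-\log|N|_v=\ell_v$. By density of the classical points in $\{|j|_v\le 1\}$, the oscillation of $G_v(\cdot,c)$ on $S$ is $O(\ell_v/V)$. Its mean is zero, so $|G_v(w,c)|\le C\ell_v/V$ for $w\in S$.

Finally, let $w,w'\in S$. Since $j$ is an open map, $w'$ is the unique boundary point of some disc $D_c$. The function $G_v(w,\cdot)$ is harmonic on $D_c$ and continuous on its closure, hence constant there. So $G_v(w,w')=G_v(w,c)\ge -C\ell_v/V$. ∎

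## 4. Upper bounds for the Green functions

We first record a Schwarz lemma.

**Lemma 4.** *Let $F\in\mathbb C_v(X)^\times\otimes\mathbb Q$ satisfy $\log|F|_v\le aL_v+b$ on $Y(\mathbb C_v)$, with $a\ge0$. Let $y\ne z$ lie in $Y(\mathbb C_v)$, and suppose $\operatorname{ord}_zF\ge T\ge0$. Then*
$$\log|F(y)|_v+TG_v(y,z)\le aL_v(y)+b+Ca\ell_v .$$

*Proof.* The divisor $\operatorname{div}F+a\,j^*(\infty)-Tz$ is effective of degree at most $aV$. Also $\int\log|F|_v\,d\nu_v\le b$. Apply (5), (6) and Proposition 3. ∎

Call $y\in Y(\mathbb C_v)$ *$v$-cuspidal* if it lies in some $D_c$ and $|q(y)|_v<\rho_v^2$. In that case put $\kappa_v(y)=-\log|s(y)|_v$. Otherwise put $\kappa_v(y)=0$.

**Lemma 5.** *Let $y\ne z$ lie in $Y(\mathbb C_v)$.*

(i) *Suppose $y\in D_c$ is $v$-cuspidal. If $z\notin D_c$, then $G_v(y,z)\le C\ell_v$. If $z\in D_c$, then $G_v(y,z)\le-\log|s(y)-s(z)|_v+C\ell_v$.*

(ii) *There is an absolute $C_1$ with the following property. If $y$ is not $v$-cuspidal and $G_v(y,z)>C_1\ell_v$, then*
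$$\log|f(y)-f(z)|_v\le-G_v(y,z)+C\ell_v$$
*for $f=A$, and for $f=x(R)$ with $R$ any marked point.*

(iii) *For $y\in Y(\overline{\mathbb Q})$ we have $\sum_v\kappa_v(y)\ll h(y)/\sqrt N+1$.*

*Proof.* (i) Let $G_{D_c}$ and $G_{D_0}$ be the Dirichlet Green functions of the discs, extended by zero. Proposition 3 and the minimum principle give, for all $z'$,
$$G_v(y,z')-G_{D_c}(y,z')\ge-\eta_v. \tag{9}$$
Sum the left side over the fibre $j^*(j(z))$. By (6), the sum is $(G^0_v-G_{D_0})(j(y),j(z))$. This is zero for finite $v$. It is $O(1)$ for infinite $v$, because $j(y)$ lies in a fixed compact subset of $D_0$.

Applying (9) to the other $V-1$ terms gives $G_v(y,z)\le G_{D_c}(y,z)+C\ell_v$. If $j(z)=j(y)$, this inequality follows by continuity. The formula for the Green function of a disc now gives (i).

(ii) By (6) and Proposition 3, $G^0_v(j(y),j(z))\ge G_v(y,z)-V\eta_v$. For large $C_1$, this forces $L_v(z)\le C\ell_v$, and we also have $L_v(y)\le C\ell_v$. If $f$ is constant there is nothing to prove. Otherwise apply Lemma 4 to $f-f(z)$ with $T=1$, using (3).

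(iii) Inequality (9) with $z'$ a cusp, together with Proposition 3, gives at every place
$$\kappa_v(y)\le\sum_{c}\big(G_v(y,c)+\eta_v\big)-\log\rho_v .$$
Since $\bar c=0$, formula (7) gives $\sum_vG_v(y,c)=h(y)/V$. The curve $X_1(N)$ has $\frac12\sum_{k\mid N}\phi(k)\phi(N/k)\le N^{3/2}$ cusps. So $X$ has at most $MN^{3/2}\ll V/\sqrt N$ cusps. Sum over $v$. ∎

**Proof of Theorem 2(b).** Use (8) with $t=A-A(y)$. We claim that
$$\gamma_v\le\kappa_v(y)+\tfrac56\log|A(y)^2-4|_v-\tfrac16L_v(y)+C\ell_v .$$

If $y$ is not $v$-cuspidal, Lemma 5(ii) gives $\gamma_v\le C\ell_v$. The other terms are $O(\ell_v)$ by (3).

If $y$ is $v$-cuspidal, Lemma 5(i) gives
$$\gamma_v\le\log|dA/ds|_v+C\ell_v=\kappa_v(y)+\log|n_c\,q\,dA/dq|_v+C\ell_v .$$
Here $|q\,dj/dq|_v$ and $|j-1728|_v$ are both $\asymp|j|_v$, with equality at finite places. So the claim follows from (1).

Now sum over $v$, using the product formula and Lemma 5(iii). We get $\|\bar y\|^2\ge(\frac16-C/\sqrt N)h(y)-C\log N$. ∎

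## 5. Proof of Theorem 2(c)

By (7), we must show that
$$\sum_vG_v(y,z)\ll(h(y)+h(z))/\sqrt N+\log N. \tag{10}$$

Put $m=\lfloor\sqrt N/100\rfloor$ and $x_k=x(kP)$. Call $y,z$ *related* if there are an isogeny $\varphi:E_y\to E_z$ and an integer $b$ such that
$$\deg\varphi\le4m^2,\qquad 1\le b\le4m,\qquad \varphi(P_y)=bP_z .$$

### 5.1. A zero estimate

**Lemma 6.** *If $y,z$ are unrelated, then the matrix $\big(x_k(y)^ix_k(z)^{i'}\big)$, with rows $1\le k<N/2$ and columns $0\le i,i'<m$, has rank $m^2$.*

*Proof.* Otherwise some nonzero polynomial of degree $<m$ in each variable vanishes at all the pairs $(x_k(y),x_k(z))$. Multiply it by the difference of the variables. We obtain a curve of bidegree $(m,m)$ in $\mathbb P^1\times\mathbb P^1$ that also passes through $(0,0)$ and $(\infty,\infty)$.

Its pullback to $E_y\times E_z$ contains the cyclic group $\Lambda$ of order $N$ generated by $(P_y,P_z)$. The pullback has class $2m\mathcal L$, where $\mathcal L=\{O\}\times E_z+E_y\times\{O\}$, so its $\mathcal L$-degree is $4m$. Hence some irreducible component $Z$, of degree $\delta=Z\cdot\mathcal L\le4m$, contains $r\ge N\delta/(4m)$ points of $\Lambda$. By the Hodge index theorem, $0\le Z^2\le\delta^2/2$.

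Let $\Lambda_0$ be the stabilizer of $Z$ in $\Lambda$. Counting pairs of points of $Z\cap\Lambda$ according to their difference gives
$$r^2\le|\Lambda_0|\,r+NZ^2\le|\Lambda_0|\,r+r^2/2 .$$
Thus $|\Lambda_0|\ge r/2>2m\delta\ge Z^2$. But $Z$ is pulled back from the quotient by $\Lambda_0$, so $|\Lambda_0|$ divides $Z^2$. Therefore $Z^2=0$, and $Z$ is a translate of an elliptic subgroup $B$.

The index $e=[\Lambda:\Lambda\cap B]=N/r$ is at most $4m/\delta$. The projections $p_1,p_2$ of $B$ are nonconstant, because $e(P_y,P_z)\in B$ and $e<N$. Their degrees have sum $\delta$. Then $\varphi=e\,p_2\hat p_1$ and $b=e\deg p_1$ show that $y,z$ are related. ∎

### 5.2. Unrelated points

Choose a set $I$ of $m^2$ rows giving a nonzero determinant in Lemma 6. Put $\theta_k=u_{kP}^{2(m-1)}\Delta^{-(m-1)/12}$, and define
$$F(w)=\det\Big(\theta_k(w)x_k(w)^i\cdot\theta_k(z)x_k(z)^{i'}\Big)_{k\in I,\ 0\le i,i'<m}.$$
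Taking the factors $\theta_k$ out of the rows, we regard $F$ as an element of $\overline{\mathbb Q}(X)^\times\otimes\mathbb Q$. It satisfies $F(y)\ne0$.

**Order at $z$.** Consider the polynomials of degree $<m$ in each of two variables. Those divisible by the $r$-th power of the difference of the variables form a subspace of dimension $(m-r)^2$. Change the columns to a basis adapted to this filtration. This shows that
$$\operatorname{ord}_zF\ge T:=\sum_{r=1}^{m-1}(m-r)^2\gg m^3 .$$

**Size.** For $w\in Y(\mathbb C_v)$ consider the $m^2\times m$ matrix $\mathsf A_w=(\theta_k(w)x_k(w)^i)$. Take an $m\times m$ minor, with rows corresponding to points $R_1,\dots,R_m$. By Vandermonde's formula and (2), the logarithm of its absolute value is
$$-\sum_{a<b}\big(\lambda_v(R_a-R_b)+\lambda_v(R_a+R_b)\big).$$
Apply (4) to the $2m$ distinct points $\pm R_a$, and remove the terms $\lambda_v(2R_a)$ using (3). This bounds the expression by $Cm(L_v(w)+\ell_v)$.

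Let $\mathsf B_w$ be an $m\times m$ submatrix whose determinant has maximal absolute value. By Cramer's rule, $\mathsf A_w=\mathsf U_w\mathsf B_w$, where all entries of $\mathsf U_w$ have absolute value at most $1$. So the matrix defining $F(w)$ equals $\mathsf U\,(\mathsf B_w\otimes\mathsf B_z)$, where $\mathsf U$ is a square matrix of size $m^2$ with entries of absolute value at most $1$. Since $\det(\mathsf B_w\otimes \mathsf B_z)=(\det \mathsf B_w\det \mathsf B_z)^m$, we obtain
$$\log|F(w)|_v\le Cm^2\big(L_v(w)+L_v(z)+\ell_v\big).$$

Apply Lemma 4 and sum over $v$. By the product formula for $F(y)$,
$$T\sum_vG_v(y,z)\le Cm^2\big(h(y)+h(z)+\log N\big).$$
This proves (10) for unrelated points.

### 5.3. Related points

Let $n=\deg\varphi$ and $\ell'_v=\ell_v+\log^+(1/|nb|_v)$. Then $\sum_v\ell_v'\ll\log N$. By Lemma 5(iii), it suffices to prove that
$$G_v(y,z)\le\kappa_v(y)+C_2\ell'_v \tag{11}$$
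at every place, for a sufficiently large absolute constant $C_2$.

**Case 1: $v$ is finite and $y$ is $v$-cuspidal.** By Lemma 5(i) we may assume that $y,z$ lie in the same disc $D_c$. Put $u=s(z)/s(y)\ne1$. It suffices to show that $|1-u|_v\ge|Nn|_v$. This is clear if $|u|_v\ne1$.

An isogeny of degree $n$ between Tate curves gives $q(y)^k=q(z)^{k'}$ for positive integers with $kk'=n$. If $|u|_v=1$, then $k=k'$, so $u^{Nn}=1$. The required inequality follows.

**Case 2: $v$ is finite and $y$ is not $v$-cuspidal.** Suppose (11) fails. The curve $E_y$ has a model with good reduction. If $v\nmid2$, our equation is one. If $v\mid2$, then (3) and [Si1, VII.1.3] show that one is obtained by a change of variables whose coefficients, and those of its inverse, are bounded by $e^{C\ell_v}$. Make the same change of variables for $E_z$.

By Lemma 5(ii) and (3), the coefficients of the two equations differ by at most $\exp(-G_v(y,z)/2+C\ell_v)$. So do the coordinates of $R_y$ and $\pm R_z$, for each marked point $R$ and a suitable sign. The factor $1/2$ allows for the square root in the second coordinate.

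Hence the two curves become equal over the local ring
$$\mathcal R=\mathcal O_{\mathbb C_v}/\{t:|t|_v<|Nnb|_v\},$$
and there $R_y=\pm R_z$. A group is not the union of two proper subgroups, so one sign works for all $R$. We may take it to be $+$. By [Si1, IV.6.1], reduction to $\mathcal R$ is injective on $Nb$-torsion.

Over $\mathcal R$, the endomorphism $\psi=\varphi-b$ kills $P$. Therefore $\deg\psi=\hat\psi\psi$ kills $P$, and so $N\mid\deg\psi$. But $\deg\psi\le(\sqrt n+b)^2<N$. Thus $\deg\psi=0$, and $\psi=0$ by rigidity [KM, §§2.4–2.6].

By injectivity of reduction, $\varphi$ kills $E_y[b]$. So $\varphi=\iota\circ[b]$ for an isomorphism $\iota$ that reduces to the identity. By injectivity again, $\iota$ carries $(P_y,Q_y)$ to $(P_z,Q_z)$. This contradicts $y\ne z$.

**Case 3: $v$ is archimedean.** Suppose (11) fails. Write $E_y=\mathbb C/(\mathbb Z\tau+\mathbb Z)$ with $\tau$ in the standard fundamental domain. For $\tau'$ near $\tau$, let $\iota$ be the real-linear map with $\iota(1)=1$ and $\iota(\tau)=\tau'$. Let $y(\tau')\in Y(\mathbb C)$ be the point obtained by transporting the level structure by $\iota$.

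We claim that $z=y(\tau')$ for some $\tau'$ with $|\tau'-\tau|\le1/N$. If $y$ is $v$-cuspidal, Lemma 5(i) gives $|1-s(z)/s(y)|\le N^{-10}$, and the claim follows.

Otherwise $\tau$ lies in a fixed compact set. Moreover, $\tau'\mapsto A(y(\tau'))$ is one of six fixed holomorphic functions with nonvanishing derivative. By Lemma 5(ii), there is $\tau'$ with $|\tau'-\tau|\le N^{-10}$ and $A(y(\tau'))=A(z)$. Each $x(R)$ is $O(N^2)$ on a disc of fixed radius about $\tau$. By Cauchy's estimate and Lemma 5(ii), its values at $y(\tau')$ and at $z$ differ by $O(N^{-8})$.

On this compact set, $-C\le\lambda_v\le\log N+C$ on nonzero $N$-torsion points. So by (2), distinct $x$-coordinates of such points are $\gg N^{-2}$ apart. Hence all the $x(R)$ agree at $y(\tau')$ and $z$. The sign argument of Case 2 gives $z=y(\tau')$, proving the claim.

Now $\varphi$ is multiplication by some $\alpha\in\mathbb C$, with $|\alpha|^2=n\operatorname{Im}\tau'/\operatorname{Im}\tau\le 9m^2$. The real-linear map $\iota^{-1}\alpha-b$ preserves the lattice of $E_y$ and kills $P_y$. So its determinant is divisible by $N$. Its operator norm is at most $10m$, so the determinant is zero.

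Write $\alpha\tau=a_1\tau'+a_2$ and $\alpha=a_3\tau'+a_4$ with integers $a_i$. Then
$$\alpha(\tau'-\tau)=a_3\tau'^2+(a_4-a_1)\tau'-a_2 .$$
The matrix $(a_i)$ has the rational eigenvalue $b$. Hence the polynomial on the right is a product of two integer polynomials of degree at most one. If it is nonzero, each factor has absolute value at least $1/2$ at $\tau'$. This gives $|\tau'-\tau|\ge1/(12m)>1/N$, which is false. So $\tau'=\tau$ and $y=z$, a contradiction.

This proves (11), and completes the proof of Theorem 2. ∎

## 6. Two Hecke relations

Let $W$ be the orthogonal sum of the spaces $\operatorname{Jac}(X)(\overline{\mathbb Q})\otimes\mathbb R$ over all components $X$ of $\mathcal X$. Its Galois invariants are $\mathcal J(\mathbb Q)\otimes\mathbb R$, where $\mathcal J=\operatorname{Pic}^0(\mathcal X)$. Define
$$T_n(E,P,Q)=\sum_{B}(E/B,P,Q),$$
where $B$ runs over the subgroups of order $n$ with $B\cap\langle P,Q\rangle=0$. Thus $T_n=0$ if $(n,M)>1$.

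These correspondences are defined over $\mathbb Q$ and take cusps to cusps, so $T_n\bar y=\overline{T_ny}$. The two projections of $T_n$ have the same degree, which is at most $\sigma_1(n)$. Pullback and pushforward by a map of degree $k$ have Néron–Tate operator norm at most $\sqrt k$. Hence $\|T_n\|\le\sigma_1(n)$.

We use Kato's theorem [Ka, Corollary 14.3], which extends work of Kolyvagin and Logachev. Combined with Shimura's theorem that nonvanishing of $L(g,1)$ is Galois invariant, it says:

> If $g$ is a newform of weight two and $L(g,1)\ne0$, then the associated abelian variety $A_g$ has finitely many $\mathbb Q$-rational points.

**Proposition 7.** *Put $U=MN\log^2(MN)$. Let $u\in\mathcal J(\mathbb Q)\otimes\mathbb R$ and $u'\in W$, and put $c_n=\langle T_nu,u'\rangle$. Then*
$$\Big|\sum_{n\ge1}c_ne^{-n/U}\Big|\le N^{-10}\|u\|\|u'\|,\qquad\Big|\sum_{n\ge1}\frac{c_n}ne^{-n/U}\Big|\le N^{-10}\|u\|\|u'\| .$$

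*Proof.* Put $N'=MN$ and $\Gamma'=\Gamma_0(N')\cap\Gamma_1(N)$.

**Step 1: $f=\sum c_nq^n$ lies in $S_2(\Gamma')$.** Send $(E,P,Q)$ to $(E/\langle Q\rangle,P_1)$, where $MP_1=P$. The image of $P_1$ has order $N'$, and it is well defined up to multiplication by integers $\equiv1\pmod N$. Together with the Weil pairing $\zeta=e_M(\frac NMP,Q)$, this gives an isomorphism
$$\mathcal X\cong X_{\Gamma'}\times\operatorname{Spec}\mathbb Q(\zeta_M).$$
For $(n,M)=1$, it identifies $T_n$ with the usual $T_n$ on the first factor and $\zeta\mapsto\zeta^n$ on the second.

So on each residue class modulo $M$, the number $c_n$ is a linear functional of the usual $T_n\in\operatorname{End}(\operatorname{Jac}X_{\Gamma'})$. By the duality between the Hecke algebra and cusp forms, the generating series of such a functional lies in $S_2(\Gamma')$. Restricting the coefficients to a residue class modulo $M$ preserves this space, because $\begin{pmatrix}1&1/M\\0&1\end{pmatrix}$ normalizes $\Gamma'$.

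**Step 2: $L(f,1)=0$.** The Tate module of $\mathcal J$ is that of $\operatorname{Jac}X_{\Gamma'}$, tensored with the permutation representation on the primitive $M$-th roots of unity. On the second factor both $T_p$ and $\mathrm{Frob}_p$ act by $\zeta\mapsto\zeta^p$.

By Eichler–Shimura theory, after extension of scalars this Tate module is a sum of two-dimensional representations attached to newforms $g$. On each of them $T_k$ acts as $a_k(g)$ for $(k,N)=1$. By Faltings' isogeny theorem, the factor of $\mathcal J$ belonging to the Galois orbit of $g$ is isogenous to a power of $A_g$.

By Kato's theorem, $\mathcal J(\mathbb Q)\otimes\mathbb C$ is therefore spanned by vectors $u$ with $T_ku=a_k(g)u$ for $(k,N)=1$, where $L(g,1)=0$. For such a vector,
$$L(f,s)=L^{(N)}(g,s)\sum_{n\mid N^\infty}c_nn^{-s},$$
where $L^{(N)}$ omits the Euler factors at primes dividing $N$. The last series converges absolutely for $\operatorname{Re}s>1/2$, by the Ramanujan bound in weight two. Thus $L(f,1)=0$. The general case follows by linearity.

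**Step 3: decay at the cusp $0$.** Take $\|u\|=\|u'\|=1$. Then $|c_n|\le\sigma_1(n)$, so $|f(\tau)|\ll(\operatorname{Im}\tau)^{-3}$ for $\operatorname{Im}\tau\le1$.

The form $\tilde f(\tau)=N'^{-1}\tau^{-2}f(-1/(N'\tau))$ lies in $S_2(\Gamma_1(N'))$. It is $O(N'^2)$ for $\operatorname{Im}\tau=1$ and $|\operatorname{Re}\tau|\le 1/2$. By periodicity and Schwarz's lemma, $|\tilde f(it)|\ll N'^2e^{-2\pi t}$ for $t\ge1$. Hence
$$|f(it)|\ll N'^3e^{-1/(N't)}\qquad(0<t\le1/N').$$
Put $t_0=1/(2\pi U)$. The first sum in the proposition is $f(it_0)$. The second is
$$2\pi\int_{t_0}^\infty f(it)\,dt=L(f,1)-2\pi\int_0^{t_0}f(it)\,dt .$$
Both are $O\big(N'^3e^{-\log^2N'}\big)$. ∎

## 7. Proof of Theorem 1

**Proposition 8.** *Fix $0<\varepsilon<1/2$. If $N$ is sufficiently large in terms of $\varepsilon$, then every non-CM point of $\mathcal Y$ has degree greater than $\sqrt{MN}\,N^{-\varepsilon}$.*

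**Proposition 8 implies Theorem 1.** CM curves have integral $j$-invariant, so [HS] covers them. Suppose $E$ has no CM, and write $E(K)_{\rm tors}\cong\mathbb Z/M\times\mathbb Z/N_1$ with $M\mid N_1$. Divide a generator of the second factor by $4$. This gives a point of $\mathcal Y$, for $N=4N_1$, of degree at most $16[K:\mathbb Q]$. So either $N$, and with it $MN$, is bounded in terms of $\varepsilon$, or $(MN)^{1/2-\varepsilon}<16[K:\mathbb Q]$.

We now prove Proposition 8. Suppose that $y\in\mathcal Y(\overline{\mathbb Q})$ is non-CM and has degree
$$d\le\sqrt{MN}\,N^{-\varepsilon}\le N^{1-\varepsilon}.$$
Let $\mathbf y$ be the sum of its Galois conjugates, so that $\bar{\mathbf y}\in\mathcal J(\mathbb Q)\otimes\mathbb R$. Below, $o(1)$ refers to $N\to\infty$ with $\varepsilon$ fixed. It is effective, and uniform in $M$ and $y$.

The number of conjugates on each component is
$$d'=d/\phi(M)\le\sqrt{N/M}\,N^{-\varepsilon+o(1)}. \tag{12}$$

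### 7.1. The height is large

The height–discrepancy inequality [BP, Theorem 8] states that a finite set $Z$ of torsion points of $E_y$ satisfies
$$\sum_vD_v(Z)\le\frac1{|Z|}\Big(\frac12\log|Z|+\frac{h(y)}{12}+\frac{16}5\Big).$$
The local discrepancies $D_v(Z)$ are nonnegative. At an archimedean place,
$$D_v(Z)=\sum_{\gamma\ne1}\hat\lambda(\gamma)\,e^{-1/(|Z|\hat\lambda(\gamma))}\Big|\frac1{|Z|}\sum_{R\in Z}\gamma(R)\Big|^2,$$
where $\gamma$ runs over the characters of $E_y(\mathbb C)$ and $\hat\lambda(\gamma)>0$.

Fix a complex embedding of $\mathbb Q(y)$, and take $\tau$ in the standard fundamental domain. By [BP, §2.2], some character has $\hat\lambda(\gamma)=\operatorname{Im}\tau/(2\pi)>1/8$. Choose $Z\subset\langle P_y,Q_y\rangle$ with $|Z|\ge MN/4$ such that $\gamma(Z)$ lies in a quarter of the unit circle.

Then $D_v(Z)\gg1$ at places of total weight at least $1/d$. Thus $MN\ll d\,(h(y)+\log N)$. With Theorem 2(b), this gives
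$$\|\bar y\|^2\gg h(y)\gg N^{1/2+\varepsilon}. \tag{13}$$

### 7.2. Hecke translates that return to $y$

Let $r_n$ and $r_{k,n}$ be the multiplicities of $y$ in $T_n\mathbf y$ and $T_kT_n\mathbf y$. Note that $r_1=1$.

**Lemma 9.** *For $Z\ge1$ we have $\sum_{n\le Z}r_n\le d(1+2\sqrt Z/N)$. Moreover,*
$$\sum_{N^{\varepsilon/2}<kn\le N^4}\frac{r_{k,n}}{kn}=o(1).$$

*Proof.* An *arrow* is an isogeny between two conjugates of $y$ that preserves $P$ and $Q$. Our triples have no nontrivial automorphisms. So $r_n$ counts the arrows of degree $n$ ending at $y$. Likewise $r_{k,n}$ counts the arrows of degree $kn$ ending at $y$, each together with a subgroup of order $n$ of its kernel.

Since there is no CM, the isogenies from a given conjugate to $E_y$, if there are any, are the nonzero multiples $e\varphi_0$ of one cyclic isogeny. For an arrow, $e$ is determined modulo $N$. This proves the first assertion.

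**The set of degrees.** Let $\mathcal S$ be the set of degrees of arrows. By Galois conjugation, each such degree occurs for an arrow ending at any prescribed conjugate. So $\mathcal S$ is closed under multiplication. Following arrows of a fixed degree backwards, we reach a cycle. Its composite is multiplication by an integer $\equiv1\pmod N$. Hence every element of $\mathcal S$ is prime to $N$.

Let $N^{\varepsilon/2}\le Z\le N^4$, and let $a$ be the least integer with $Z^a\ge N^2$. Then $a\le a_0=\lceil4/\varepsilon\rceil$ and $Z^a\le N^6$. The divisor bound and the first assertion give
$$|\mathcal S\cap[1,Z]|^a\le N^{o(1)}\,|\mathcal S\cap[1,Z^a]|\le N^{-\varepsilon+o(1)}Z^{a/2}.$$
Summing over dyadic intervals, we obtain
$$\sum_{D\in\mathcal S,\ N^{\varepsilon/2}<D\le N^4}D^{-1/2}\le N^{-\varepsilon/a_0+o(1)}. \tag{14}$$

**Arrows of a given degree.** We claim that $E_y$ has at most $\sqrt{n_0}$ cyclic subgroups of order $n_0$ whose quotient is a conjugate of $E_y$. We use Elkies' trees [El].

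For a prime $p$, the curves isogenous to $E_y$, taken up to isogenies of degree prime to $p$, form a $(p+1)$-regular tree. The Galois stabilizer of the isogeny class acts on this tree with finite orbits. So it fixes a vertex or the midpoint of an edge, and all the conjugates in the isogeny class are equidistant from this centre.

A geodesic of length $i$ from $E_y$ to such a conjugate is forced, except for its last $\lfloor i/2\rfloor$ steps. There are therefore at most $p^{\lfloor i/2\rfloor}$ possible endpoints. Taking the product over $p$ proves the claim.

Let $e\varphi_0$ be an arrow of degree $D=e^2n_0$ ending at $y$. Since $(D,N)=1$, the arrow and its source are determined by $|e|$ and the cyclic group $\ker\hat\varphi_0$. Its kernel is $\mathbb Z/e\times\mathbb Z/en_0$, which has at most $|e|\sigma_0(D)^2$ subgroups. Here $\sigma_0$ counts divisors. Hence
$$\sum_{kn=D}r_{k,n}\le\sigma_0(D)^3\sqrt D ,$$
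and the left side vanishes unless $D\in\mathcal S$. Now apply (14). ∎

### 7.3. The contradiction

Put
$$b_n=\frac{\langle T_n\bar{\mathbf y},\bar y\rangle}{\|\bar y\|^2},\qquad b_{k,n}=\frac{\langle T_kT_n\bar{\mathbf y},\bar y\rangle}{\|\bar y\|^2},\qquad n^*=n\log^2(3n).$$
At most $d'\sigma_1(n)\le d'n\log(3n)$ points of $T_n\mathbf y$ lie on the component of $y$. An isogeny of degree $n$ changes $h$ by at most $12\log n+O(1)$ [Paz].

Apply Theorem 2(a) and (c) to the points different from $y$, and use (13). With $\vartheta=d'/V$, we obtain
$$r_n-Cn^*d'/\sqrt N\ \le\ b_n\ \le\ r_n+Cn^*\vartheta, \tag{15}$$
$$b_{k,n}\le r_{k,n}+Ck^*n^*\vartheta. \tag{16}$$

Put $Z_0=N^{\varepsilon/2}$ and $Z_1=\sqrt{MN}\le N$. By (12),
$$U=Z_1^2N^{o(1)},\qquad\vartheta\le Z_1^{-3}N^{-\varepsilon+o(1)},\qquad d\le Z_1N^{-\varepsilon}.$$

Since $\|\bar{\mathbf y}\|\le d\|\bar y\|$, the second relation of Proposition 7 gives
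$$\sum_{n\ge1}\frac{b_n}ne^{-n/U}=o(1). \tag{17}$$
We show that this sum is at least $1-o(1)$. Write $b_n^\pm=\max(\pm b_n,0)$.

**The range $n\le Z_0$.** By (12), the lower bound in (15) and $r_1=1$,
$$\sum_{n\le Z_0}\frac{b_n}ne^{-n/U}\ge e^{-1/U}-N^{o(1)}\frac{Z_0d'}{\sqrt N}=1-o(1).$$

**The range $Z_0<n\le Z_1$.** Apply the second relation of Proposition 7 to $u=T_n\bar{\mathbf y}$, whose norm is at most $N^3\|\bar y\|$. The term $k=1$ of that relation is $e^{-1/U}b_n$. Bounding the other terms by (16) gives
$$b_n^-\ll N^{-7}+\sum_{k\ge2}\frac{e^{-k/U}}k\big(r_{k,n}+k^*n^*\vartheta\big).$$
Divide by $n$ and sum over the range. The terms $r_{k,n}$ with $kn\le N^4$ contribute $o(1)$, by Lemma 9. Those with $kn>N^4$ have $k>N^3$. They contribute $o(1)$ because $U\le N^{2+o(1)}$ and $r_{k,n}\le d\,k^*n^*$. Therefore
$$\sum_{Z_0<n\le Z_1}\frac{b_n^-}n\le o(1)+N^{o(1)}UZ_1\vartheta=o(1).$$

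**The range $n>Z_1$.** Use the first relation of Proposition 7, then the upper bound in (15) and Lemma 9. This gives
$$\sum_nb_n^-e^{-n/U}\le N^{-9}+\sum_nb_n^+e^{-n/U}\ll d\Big(1+\frac{\sqrt U}N\Big)+N^{o(1)}U^2\vartheta\le Z_1N^{-\varepsilon+o(1)} .$$
Hence $\sum_{n>Z_1}b_n^-e^{-n/U}/n=o(1)$.

The three ranges together show that the sum in (17) is at least $1-o(1)$. For large $N$ this is a contradiction. Proposition 8 and Theorem 1 follow. ∎
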